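\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{Factorization homology of knots and Vassiliev invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calG}{\mathcal G}
\newcommand{\calK}{\mathcal K}
\newcommand{\calM}{\mathcal M}
\newcommand{\calU}{\mathcal U}
\newcommand{\Disk}{\mathrm{Disk}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Ch}{\mathrm{Ch}}
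\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the knot homology theories of Ayala, Francis and Tanaka, given by factorization homology in rational chain complexes, distinguish exactly the same knots as rational Vassiliev invariants do. The Betti numbers of a single such theory already achieve this.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Factorization homology integrates an algebra over the little discs operad $E_n$ along a framed $n$-manifold~\cite{AF,HA}. D.~Ayala, J.~Francis and H.~L.~Tanaka extended it to stratified spaces~\cite{AFT0,AFT}. For a curve in a $3$-manifold the coefficients form a $\Disk^{\mathrm{fr}}_{1\subset3}$-algebra $\calA$. It consists of an $E_3$-algebra, an associative algebra, and an $E_2$-map from the Hochschild chains of the former to the Hochschild cochains of the latter. Every such $\calA$ in chain complexes gives a homology theory of framed knots
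\begin{equation}\label{eq:theory}
K\longmapsto H_*\Bigl(\int_K\calA\Bigr),\qquad \int_K\calA:=\int_{(\R^3,K)}\calA.
\end{equation}
In the introductions of \cite{AFT0,AFT} this construction is proposed as a source of knot homology theories similar to Khovanov homology. This raises the question of which knots the theories~\eqref{eq:theory} can tell apart.

Two kinds of examples have been studied. The factorization homology of a free algebra is assembled from configuration spaces of the knot and of its complement. With values in spaces it therefore separates the trefoil from the unknot \cite[Remark~4.14]{AFT}. In chain complexes this example disappears, since the chains on these configuration spaces do not depend on the knot, see Lemma~\ref{l:conf}. More recently, Costello, Francis and Gwilliam~\cite{CFG} obtained the Reshetikhin--Turaev invariants from the {\it Wilson loop} map
\begin{equation}\label{eq:wilson0}
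\int_{S^1\times\R^2}A\longrightarrow\int_{\R^3}A\simeq A
\end{equation}
induced by a tubular neighborhood of the knot, where $A$ is the $E_3$-algebra of Chern--Simons theory. Their invariant is an element of a homology group, while the group is the same for all knots. The same holds for the earlier theorem of Voli\'c~\cite{Volic}, which finds all rational Vassiliev invariants in the homology version of the Goodwillie--Weiss tower. We are not aware of a previous example in which the groups~\eqref{eq:theory} depend on the knot type, nor of any restriction on what they can detect.

In this paper we answer the question over $\Q$.

\subsection{Main theorems}\label{ss:main}
From now on a {\it disc algebra} over a field $k$ is a $\Disk^{\mathrm{fr}}_{1\subset3}$-algebra in chain complexes over $k$. Knots are oriented.

\begin{mainthm}\label{thm:A}
There is a connected disc algebra $\calU$ of finite type over $\Q$ such that, for any framed knots $K$ and $K'$, the following conditions are equivalent:
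\renewcommand{\theenumi}{\alph{enumi}}
\begin{enumerate}
\item $K$ and $K'$ have the same self-linking number and the same rational Vassiliev invariants;
\item $\int_K\calA\simeq\int_{K'}\calA$ for all disc algebras $\calA$ over $\Q$, naturally in $\calA$;
\item $\int_K\calU$ and $\int_{K'}\calU$ have the same Betti numbers.
\end{enumerate}
\end{mainthm}

A complex is of {\it finite type} if its homology is bounded below and finite-dimensional in each degree. It is {\it connected} if $H_{<0}=0$ and $H_0=k$. We apply these terms to a disc algebra when they hold for both of its underlying complexes. The Betti numbers in~(c) are finite. In~(b) no finiteness, nilpotence or completeness is assumed of $\calA$.

The implication from (a) to (b) has a version over every field.

\begin{mainthm}\label{thm:B}
Let $K$ and $K'$ have the same self-linking number and the same Vassiliev invariants with values in all abelian groups. Then $\int_K\calA\simeq\int_{K'}\calA$, naturally in $\calA$, for disc algebras over any field.
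\end{mainthm}

\begin{remark}
For a fixed self-linking number, the Betti numbers of $\int_K\calU$ separate the unknot and the two trefoils. They also separate the Conway knot from its mutant, the Kinoshita--Terasaka knot, by~\cite{MC}. Some theory~\eqref{eq:theory} over $\Q$ detects the unknot, detects orientation, or classifies knots if and only if rational Vassiliev invariants do.
\end{remark}

\begin{remark}
The algebra $\calU$ depends on infinitely many choices. The graded algebras it is built from detect knots through ranks of differentials, not through Euler characteristics, compare Remark~\ref{r:euler}. We do not prove a converse to Theorem~\ref{thm:B} in positive characteristic, and we do not treat links with several components.
\end{remark}

\section{Preliminaries}\label{s:prelim}

\subsection{Framed pairs and disc algebras}\label{ss:pairs}
A {\it framed pair} $X=(M,L)$ is a parallelized $3$-manifold $M$ with a properly embedded oriented curve $L$ and a homotopy from the unit tangent map $L\to S^2$ to the constant map $e_1$. All pairs are interiors of compact ones. Morphisms are open embeddings $f$ with $f^{-1}(L')=L$, together with a homotopy of framings. Disjoint union makes this a symmetric monoidal $\infty$-category. Its full subcategory $\Disk=\Disk^{\mathrm{fr}}_{1\subset3}$ consists of the unions $D_{i,j}$ of $i$ copies of $(\R^3,\R)$ and $j$ copies of $(\R^3,\emptyset)$. One has
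\begin{equation}\label{eq:conf}
\Map(D_{i,j},X)\simeq\Conf_i(L)\times\Conf_j(M\setminus L).
\end{equation}

For an open set $U\subset S^1$, let $\calE(U)$ be the space of embeddings $U\to\R^3$ with a homotopy of the unit tangent map to $e_1$. It is equivalent, naturally in $U$, to the space of framed embeddings $U\times\R^2\to\R^3$. A {\it framed knot} is a point of $\calE(S^1)$. The homotopy trivializes the normal bundle and so defines a self-linking number. Changing the homotopy by a generator of $\pi_2S^2$ changes this number by~$2$. Thus framed knots are classified by the knot type and the self-linking number, which is odd. The same holds for framed long knots, for which the number is even.

A disc algebra is a symmetric monoidal functor $\calA\colon\Disk\to\Ch_k$ to the $\infty$-category of chain complexes. We also use graded complexes, filtered complexes and modules over a commutative ring as targets. We need the following results of \cite[Section~2]{AFT}, valid for any presentably symmetric monoidal target.
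\begin{itemize}
\item $\int_X\calA$ is the colimit of $\calA$ over the sifted $\infty$-category $\Disk_{/X}$. Hence it commutes with tensor products and filtered colimits of algebras, and with colimit-preserving symmetric monoidal functors.
\item ({\it Excision}) If $X$ is glued from $X_-$ and $X_+$ along a collar $\R\times X_0$, then $\int_X\calA\simeq\int_{X_-}\calA\otimes_{\int_{\R\times X_0}\calA}\int_{X_+}\calA$. Conversely, a symmetric monoidal functor with this property is the factorization homology of its restriction to $\Disk$.
\end{itemize}

In particular, an associative algebra $C$ and an $E_3$-algebra $A$ define disc algebras $C^{(1)}$ and $A^{(3)}$ whose factorization homology on $(M,L)$ is the unstratified one of $C$ on $L$ and of $A$ on $M$, respectively. By the tubular neighborhood theorem, $L\mapsto(L\times\R^2,L)$ is left adjoint to $(M,L)\mapsto L$. The counit turns a map of associative algebras $C\to A$ into a map $C^{(1)}\to A^{(3)}$. On a framed knot $K$ it induces
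\begin{equation}\label{eq:wilson}
W_K\colon\HH(C)\longrightarrow\HH(A)\longrightarrow A,
\end{equation}
where $\HH$ denotes Hochschild chains and the second arrow is~\eqref{eq:wilson0}.

\subsection{Homotopy setting}\label{ss:htpy}
Tensor products, quotients and mapping objects are derived unless an explicit dg model is being described. Let $\calM$ be the $\infty$-category of functors $\Disk^{\mathrm{op}}\to\Ch_k$ with Day convolution,
\[
(P\otimes Q)(D)=\bigoplus_{D=D'\sqcup D''}P(D')\otimes Q(D'').
\]
Let $\calM_n$ be its truncation to the objects $D_{i,j}$ with $i+j\leq n$. By this formula, $\calM_n$ inherits the tensor product and the restriction $\calM\to\calM_n$ is symmetric monoidal. We give $\calM_n$ the objectwise $t$-structure. For a framed pair $X$ put
\[
P_X=C_*(\Map(-,X);k)\in\calM .
\]
This is the factorization homology of the Yoneda functor, so it satisfies excision. For every disc algebra,
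\begin{equation}\label{eq:coend}
\int_X\calA\simeq P_X\otimes_{\Disk}\calA .
\end{equation}

\begin{lemma}\label{l:base}
Let $R$ be a commutative, possibly graded, $\Q$-algebra and $\calA$ a disc algebra in $R$-modules. Then $\int_K\calA$ is the same whether it is computed over $R$ or over $\Q$.
\end{lemma}
\begin{proof}
A tensor product over $R$ of $s$ modules is obtained from their tensor product over $\Q$ by applying $-\otimes_{R^{\otimes s}}R$. Taking the colimit over the sifted category of discs in $(\R^3,K)$ gives
\[
\int^R_K\calA\simeq\Bigl(\int_K^\Q\calA\Bigr)\otimes_{\int_K^\Q R^{(3)}}R .
\]
But $\int_K^\Q R^{(3)}\simeq\int_{\R^3}R\simeq R$.
\end{proof}

Auxiliary gradings are called {\it weights} and carry no signs. A weight-graded complex $Z=\bigoplus_{w\geq0}Z^w$ over $\Q$ is {\it admissible} if $Z^0\simeq\Q$, each $Z^w$ is of finite type, and there is a constant $c$ such that $H_iZ^w=0$ for $i<-cw$.

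\begin{lemma}\label{l:adm}
If a graded disc algebra $\calG$ is admissible, then so is $\int_X\calG$.
\end{lemma}
\begin{proof}
Admissible complexes are closed under tensor products. They are also closed under two-sided bar constructions, because the normalized bar construction has length at most $w$ in weight $w$. The claim follows from excision by induction over handle decompositions.
\end{proof}

For an even integer $\mu$, the {\it regrading} $Z\mapsto Z^{[\mu]}=\bigoplus_wZ^w[\mu w]$ is symmetric monoidal and preserves colimits. Hence it commutes with factorization homology.

\section{Proof of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{s:proof}

We start with the upper bound. The following statement is proved in Section~\ref{s:upper}.

\begin{proposition}\label{p:upper}
Assume either the hypothesis of Theorem~\ref{thm:B}, or that $k=\Q$ and condition~(a) of Theorem~\ref{thm:A} holds. Then $P_K\simeq P_{K'}$ in $\calM_n$ for every $n$.
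\end{proposition}

We claim that $P_K\simeq P_{K'}$ in $\calM$ as well. Let $S_n$ be the set of homotopy classes of equivalences $P_K\to P_{K'}$ in $\calM_n$. It is a non-empty torsor under the units of the algebra $Q_n=H_0\End_{\calM_n}(P_K)$. The truncated disc category has finitely many objects. By~\eqref{eq:conf}, its mapping spaces and the values of $P_K$ have finite-dimensional homology. The cobar complex computing $\End_{\calM_n}(P_K)$ then shows that $Q_n$ is finite-dimensional.

Consequently, for fixed $n$ the images of $Q_m\to Q_n$ stabilize as $m\to\infty$. A surjection of finite-dimensional algebras is surjective on units, so the images of $Q_m^\times\to Q_n^\times$ stabilize. The images of $S_m\to S_n$ are nested orbits of these groups and stabilize too. Therefore $\lim_nS_n\neq\emptyset$. By the Milnor sequence, a point of this limit is represented by a map $P_K\to P_{K'}$ in $\calM$, and this map is an objectwise equivalence. Together with~\eqref{eq:coend}, this proves Theorem~\ref{thm:B} and the implication (a)$\Rightarrow$(b).

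Clearly (b) implies (c) for any $\calU$. It remains to construct $\calU$ so that (c) implies~(a). Let $k=\Q$. The next statement is proved in Section~\ref{s:lower}.

\begin{proposition}\label{p:lower}
Suppose that $K$ and $K'$ do not satisfy~(a). Then there are a map $\calA_0\to\calA_1$ of disc algebras of finite type and an integer $i$ such that the induced map on $H_i$ of factorization homology is zero for $K$ and non-zero for $K'$.
\end{proposition}

A Rees construction converts this difference of ranks into a difference of Betti numbers.

\begin{lemma}\label{l:rees}
If $K$ and $K'$ do not satisfy~(a), then there is an admissible disc algebra $\calG$ such that $\int_K\calG$ and $\int_{K'}\calG$ have different Betti numbers in some weight.
\end{lemma}
\begin{proof}
Any sequence of algebra maps $F_0\to F_1\to\cdots$ is a filtered algebra, since $\max(j,j')\leq j+j'$. Its factorization homology is a filtered complex. The $j$-th stage of this complex depends only on $F_0,\dots,F_j$, and its colimit is the factorization homology of the colimit.

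Apply this first to $\Q\to\calA_0\to\calA_0\to\cdots$. A class in $H_i\int_{K'}\calA_0$ with non-zero image in $H_i\int_{K'}\calA_1$ comes from some stage $s\geq1$. Now take
\[
F_0=\Q,\qquad F_1=\dots=F_s=\calA_0,\qquad F_j=\calA_1\text{ for }j>s,
\]
and denote the stages of factorization homology by $F_j(K)$. Filtered complexes are graded $\Q[u]$-modules, with $u$ of weight one. The Rees algebra $\calG'=\bigoplus_jF_ju^j$ is admissible, and so is $\calG'/u^l$ for $l\geq1$. By Lemma~\ref{l:base}, regarding them as disc algebras over $\Q$, one has
\begin{equation}\label{eq:rees}
\Bigl(\int_K\calG'\Bigr)^j\simeq F_j(K),\qquad
\Bigl(\int_K\calG'/u^{j-s}\Bigr)^j\simeq F_j(K)/F_s(K)\quad(j>s).
\end{equation}
These complexes are of finite type by Lemma~\ref{l:adm}.

The map $F_s(K)\to\int_K\calA_1$ factors through $\int_K\calA_0$, so it is zero on $H_i$. As $H_iF_s(K)$ is finite-dimensional, $H_iF_s(K)\to H_iF_j(K)$ is zero for some $j>s$. For $K'$ the corresponding map is non-zero by the choice of~$s$. In a bounded below exact sequence of finite-dimensional spaces, the dimensions determine the ranks of all maps. Hence one of $F_s$, $F_j$, $F_j/F_s$ has different Betti numbers for $K$ and $K'$. By~\eqref{eq:rees} we can take $\calG=\calG'$ or $\calG=\calG'/u^{j-s}$.
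\end{proof}

Let $w$ be the least weight in which the Betti numbers in Lemma~\ref{l:rees} differ, say in degree $d$. After regrading, higher weights contribute only to degrees $\geq(\mu-c)(w+1)$, and this exceeds $\mu w+d$ for large $\mu$. Thus, for all large even $\mu$, the algebra $\calG^{[\mu]}$ is connected and of finite type, and its Poincar\'e series on $K$ and $K'$ differ. Moreover, apart from $H_0=\Q$, neither $\calG^{[\mu]}$ nor its factorization homology has homology below degree $\mu-c$.

There are countably many pairs of isotopy classes that violate (a). Enumerate them as $(K_l,K'_l)$, $l\geq1$. We define $\calU_l$ inductively, starting from $\calU_0=\Q$. If the Betti numbers for $\calU_{l-1}$ already separate $K_l$ from $K_l'$, put $\calU_l=\calU_{l-1}$. Otherwise put $\calU_l=\calU_{l-1}\otimes\calG^{[\mu]}$, with $\calG$ chosen for this pair. Poincar\'e series multiply and are non-zero, so $\calU_l$ separates $K_l$ from $K'_l$. We take $\mu$ so large that $\mu-c$ exceeds $l$ and all the degrees in which the earlier pairs are first separated. The colimit $\calU$ of the $\calU_l$ stabilizes in each degree, and so does its factorization homology. It is connected and of finite type, and it separates every pair. This finishes the proof of Theorem~\ref{thm:A}.

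\section{Proof of Proposition~\ref{p:upper}}\label{s:upper}

Fix $n$. We will show that string links act by automorphisms on certain algebras in $\calM_n$, through nilpotent groups whose class is bounded independently of the number of strands. This action is an analogue of the one on nilpotent quotients of free groups~\cite{HL}.

For a group $G$, let $I_G\subset k[G]$ be the augmentation ideal. We say that a $G$-module has {\it length} at most $\ell$ if it is killed by $I_G^\ell$. Length is subadditive in exact sequences.

\begin{lemma}[cf.~\cite{BCT}]\label{l:conf}
Consider oriented $3$-manifolds and orientation-preserving open embeddings.
\renewcommand{\theenumi}{\roman{enumi}}
\begin{enumerate}
\item If $N\to N'$ is an isomorphism on homology, then so is $\Conf_j(N)\to\Conf_j(N')$.
\item Let $G$ be the group of automorphisms of $H_*\Conf_j(N)$ generated by all $f_{0*}^{-1}f_{1*}$, where $f_0,f_1\colon N\to N'$ induce the same isomorphism on homology. Then the length of $H_*\Conf_j(N)$ is bounded in terms of $j$ alone.
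\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z_i\subset N^j$ be the closed set of tuples with at most $i$ distinct entries. Then $Z_i\setminus Z_{i-1}$ is a disjoint union of copies of $\Conf_i(N)$. The long exact sequences of the pairs $(Z_i,Z_{i-1})$ in compactly supported cohomology are covariant for open embeddings. Poincar\'e duality naturally identifies $H^*_c\Conf_i(N)$ with $H_*\Conf_i(N)$, and $H_c^*(N^j)$ with $H_*(N)^{\otimes j}$, up to a change of degrees. By induction on $j$ and the five lemma, a homology equivalence induces isomorphisms on all terms of these sequences. This gives~(i). Hence the free group on the pairs $(f_0,f_1)$ acts on the sequences. It acts trivially on $H_*(N)^{\otimes j}$, and the same induction gives~(ii).
\end{proof}

For example, (i) applies to the inclusion in $\R^3\setminus K$ of a neighborhood of a meridian joined by an arc to a large sphere. This justifies the statement about free algebras in the introduction.

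The next lemma adapts a theorem of Dror and Zabrodsky on self-equivalences of spaces~\cite{DZ}.

\begin{lemma}\label{l:nilp}
Let $R$ be an associative algebra in $\calM_n$ with homology in degrees $0,\dots,d$. Let $G\subset\pi_0\Aut(R)$ be a subgroup that acts trivially on $H_0R$ and with length at most $\ell$ on $H_*R$. Then $G$ is nilpotent of class bounded in terms of $d$ and $\ell$. If $k=\Q$, then $G$ is torsion-free.
\end{lemma}
\begin{proof}
Let $R_e=\tau_{\leq e}R$ and $M=H_eR$, where $1\leq e\leq d$. Let $\Omega$ be the bimodule fiber of the multiplication of $R_{e-1}$. By \cite[Section~7.4.1]{HA}, $R_e$ is a square-zero extension of $R_{e-1}$ by $M[e]$, and such extensions are equivalent to triples consisting of $R_{e-1}$, $M$ and a bimodule map $\Omega\to M[e+1]$. This gives a long exact sequence ending in
\begin{equation}\label{eq:les}
\cdots\to\pi_1\Aut(R_{e-1})\to\Delta_e\to\pi_0\Aut(R_e)\to\pi_0\Aut(R_{e-1})\times\Aut(M),
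\end{equation}
where $\Delta_e=\pi_0\Map(\Omega,M[e])$. Conjugation on the image of $\Delta_e$ is induced by the natural action on $\Delta_e$.

The bar resolution of $\Omega$ is built from the free bimodules on $R_{e-1}^{\otimes p}[p-1]$, $p\geq1$. Combining it with Postnikov filtrations, we get a $G$-invariant filtration of $\Delta_e$ whose quotients are subquotients of
\[
\mathrm{Ext}^{e+1-p-q}_{\calM_n}\bigl(H_q(R_{e-1}^{\otimes p}),M\bigr),\qquad p\geq1,\ q\geq0,\ p+q\leq e+1 .
\]
By the K\"unneth formula the first argument has length at most $p\ell$. Filtering both arguments by powers of $I_G$ shows that the Ext group has length at most $p\ell^2$. So the length of $\Delta_e$ is bounded in terms of $e$ and $\ell$.

Let $G_e\subset G$ consist of the elements that act trivially on $H_*R$ and are trivial in $\pi_0\Aut(R_e)$. The $\ell$-th term of the lower central series of $G$ lies in $1+I_G^\ell$, hence in $G_0$. One has $G_d=1$, and by~\eqref{eq:les} the $G$-module $G_{e-1}/G_e$ embeds in a quotient of $\Delta_e$. This proves the first claim.

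Let $k=\Q$. An element of finite order acts unipotently on $H_*R$, hence trivially, so it lies in $G_0$. The space $\Aut(R_0)$ is discrete, and the homotopy groups of $\Map(\Omega,M[e])$ are vector spaces. By induction,~\eqref{eq:les} shows that $\pi_i\Aut(R_e)$ is uniquely divisible for $i\geq1$. The image of $\pi_1\Aut(R_{e-1})$ in $\Delta_e$ is therefore a subspace, and every $G_{e-1}/G_e$ is torsion-free.
\end{proof}

We regard $e_1$ as the vertical direction. For a finite sequence of signs $\sigma$, let $Y_\sigma$ be $\R^3$ with vertical lines oriented according to $\sigma$. We frame the upward lines by the constant homotopy and the downward ones by a fixed path from $-e_1$ to $e_1$. Vertical stacking makes $R_\sigma=P_{Y_\sigma}$ an associative algebra in $\calM_n$. A framed tangle $T\subset\R^3$ that agrees with $Y_\sigma$ far below and with $Y_{\sigma'}$ far above gives an $R_\sigma$-$R_{\sigma'}$-bimodule $P_T$, pointed by the empty configuration. By excision, stacking of tangles corresponds to the relative tensor product of pointed bimodules.

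Suppose that $T$ is a string link, that is, $\sigma=\sigma'$ and each component joins a bottom line to the corresponding top line. The inclusions of the two ends induce the same isomorphism on the homology of complements, since meridians go to meridians. On the curves they are isotopic isotopy equivalences. By~\eqref{eq:conf} and Lemma~\ref{l:conf}(i), both maps $f_0,f_1\colon R_\sigma\to P_T$ given by acting on the base point are equivalences. Hence $P_T$ is a free left module on its base point, and the right action is given by an algebra automorphism
\[
\theta_T\in\pi_0\Aut(R_\sigma)
\]
with underlying map $f_0^{-1}f_1$. The class $\theta_T$ and the pointed bimodule $P_T$ determine each other, and $T\mapsto\theta_T$ takes stacking to composition.

Let $G_\sigma$ be the group generated by all $\theta_T$. It acts trivially on $H_0R_\sigma$, and $R_\sigma$ has homology in degrees at most $3n$. By Lemmas~\ref{l:conf}(ii) and~\ref{l:nilp}, there is an integer $N\geq2$, depending only on $n$, such that the $N$-th term $\gamma_NG_\sigma$ of the lower central series is trivial for all $\sigma$. For $k=\Q$ all $G_\sigma$ are torsion-free.

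The tangent vectors of each strand of a pure braid $\beta$ stay in an open hemisphere. This gives $\beta$ a canonical framing, for which $\beta\mapsto\theta_\beta$ is a homomorphism. We conclude that
\begin{equation}\label{eq:braid}
P_\beta\simeq R_\sigma\quad\text{as pointed bimodules, if $\beta$ lies in $\gamma_N$ of the pure braid group.}
\end{equation}

Let $\calK$ be the commutative monoid of long knots, or equivalently of knots. Give a long knot the framing with self-linking number zero and tie it into a thin cylinder around the first line of $Y_{(+,-)}$. This defines a homomorphism $\theta\colon\calK\to G_{(+,-)}$.

Write $K\sim_NK'$ if $K$ and $K'$ are related by a sequence of insertions of pure braids lying in $\gamma_N$, on any number of strands. We use the following theorem of Goussarov, Habiro and Stanford~\cite{Gou}, \cite[Section~6]{Habiro}, \cite{Stanford}. The quotient $\calK/{\sim_N}$ is an abelian group, and the projection $\calK\to\calK/{\sim_N}$ is a Vassiliev invariant of order less than $N$.

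We claim that $\theta$ factors through this quotient. If two knots differ by one insertion, their two-strand string links are isotopic to $T_1T_2$ and $T_1\beta T_2$. As $S^2$ is simply connected, we can assume that the framing of $T_1T_2$ is standard at the middle level. Inserting $\beta$ changes the self-linking number by twice a signed sum of linking numbers of strands of $\beta$. These vanish because $N\geq2$. So $T_1\beta T_2$ has the prescribed framing, and the claim follows from~\eqref{eq:braid}.

Under the hypothesis of Theorem~\ref{thm:B} we have $K\sim_NK'$, so $\theta(K)=\theta(K')$. Under condition~(a), $K$ and $K'$ have the same image in $(\calK/{\sim_N})\otimes\Q$. Then $\theta(K)\theta(K')^{-1}$ has finite order, and for $k=\Q$ it is trivial. In both cases the two string links have equivalent bimodules. Close them up with the same cup and cap, framed so as to produce the given self-linking number. Excision yields $P_K\simeq P_{K'}$ in $\calM_n$. \qed

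\begin{remark}\label{r:euler}
The automorphism $\theta(K)$ is also defined before truncation. So for a fixed self-linking number, $\int_K\calA$ is a two-sided bar construction in which only one of the module structures depends on $K$. Let $\calA$ be admissible, with finite-dimensional homology in each weight. Then the first page of the normalized bar spectral sequence is finite-dimensional in each weight and does not depend on $K$ as a vector space. Hence the Betti numbers in each weight are bounded independently of $K$, and the graded Euler characteristic is that of the unknot. In particular, no such theory categorifies the Jones polynomial.
\end{remark}

\section{Proof of Proposition~\ref{p:lower}}\label{s:lower}

We first construct a Wilson loop that takes different values on $K$ and~$K'$. Lemmas~\ref{l:symbol} and~\ref{l:weight} below are a form of Voli\'c's theorem~\cite{Volic}, expressed through a trace of holonomy as in~\cite{CFG}. Then we modify the algebras so that the map~\eqref{eq:wilson} vanishes for $K$ on an entire homology group.

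A singular framed knot $K^\times$ with $n$ transverse double points has $2^n$ framed resolutions. Denote their alternating sum by $[K^\times]$. The self-linking number is an invariant of order one. Since (a) fails, some rational invariant $v$ of framed knots, of finite order $n\geq1$, has $v(K)\neq v(K')$. Take $n$ minimal. Then
\begin{equation}\label{eq:diff}
K'-K=\sum_l\lambda_l[K_l^\times],\qquad\sum_l\lambda_l\,\omega(\Gamma_l)\neq0 .
\end{equation}
Here $K^\times_l$ has $n$ double points and chord diagram $\Gamma_l$, and $\omega$ is the weight system of~$v$. It satisfies the four-term relation~\cite{BN}.

Put $r=2n$ and $\Lambda=\Q[t]/t^{r+1}$, with $t$ of degree $0$ and weight $-1$. Until the last paragraph we work over $\Lambda$. Every dg $\Lambda$-module written below is the reduction of a complex of free $\Q[t]$-modules, so its derived reduction modulo $t$ is the naive one. As $t$ is nilpotent, equivalences can be checked modulo~$t$.

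\subsection{The trace of holonomy}
Let $V$ be the vector space spanned by the entries of an $r\times r$ matrix $a=(a_{ij})$, of degree $-1$ and weight $1$. Let $B$ be the free associative $\Lambda$-algebra on $V$, and $A$ the free Poisson $\Lambda$-algebra on $V$ with bracket of degree $2$. Both get the differential
\[
da=-t\,a^2 .
\]
The map of chain operads $C_*(E_1;\Q)\to C_*(E_3;\Q)$ is formal~\cite{FW}; over $\R$ this is due to~\cite{LV}. Hence $A$ is an $E_3$-algebra whose underlying associative algebra is given by the commutative product, and we have a map $B\to A$. Modulo $t$ it is the canonical map from the free $E_1$-algebra to the free $E_3$-algebra on $V$.

We use a small model for Hochschild chains. Let $D_B$ be the free graded $B$-bimodule on a generator $e$ of degree $0$ and generators $\nabla v$ of degree $|v|+1$, linear in $v\in V$. Extend $\nabla$ to a derivation $B\to D_B$ of degree one and set
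\[
de=0,\qquad d\nabla v=ve-ev-\nabla dv .
\]
The map $D_B\to B$ with $e\mapsto1$ and $\nabla v\mapsto0$ is an equivalence. The commutator quotient $(D_B)_\natural=D_B/[B,D_B]$ computes $\HH(B)$, and so does $(D_B\otimes_B\dots\otimes_BD_B)_\natural$. Indeed, modulo $t$ this is the standard resolution of a tensor algebra. The matrix
\[
h=e\cdot\mathrm{Id}-t\,\nabla a\qquad\text{satisfies}\qquad dh=-t(ah-ha).
\]
Therefore $\tr h$ and $\tr(h\otimes_B\dots\otimes_Bh)$ are cycles of degree and weight zero. They represent the same class, as one sees by applying $D_B\to B$ to all factors but one. Define
\[
J(K)=W_K(\tr h)\in H_0(A).
\]

For a diagram $\Gamma$ with $n$ chords, number the endpoints $1,\dots,r$ in cyclic order and put
\[
x_\Gamma=\sum_{i_1,\dots,i_r}\ \prod_{\{p,q\}\in\Gamma}\{a_{i_pi_{p+1}},a_{i_qi_{q+1}}\},\qquad i_{r+1}=i_1 .
\]
This makes sense because the bracket is symmetric on $V$ and takes values in degree zero.

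\begin{lemma}\label{l:symbol}
If $K^\times$ has $n$ double points and chord diagram $\Gamma$, then $J([K^\times])=\pm t^rx_\Gamma$, with a sign that depends only on $n$.
\end{lemma}
\begin{proof}
Choose small closed arcs $I_1,\dots,I_r\subset S^1$ around the preimages of the double points. For $S\subset\{1,\dots,r\}$ put $U_S=S^1\setminus\bigcup_{p\in S}I_p$. Let $F(U)$ be the weight zero part of $\int_UB$. Functoriality of factorization homology gives pairings
\begin{equation}\label{eq:pair}
C_*\calE(U)\otimes F(U)\to A,
\end{equation}
coherently in $U$. So the total fiber of the cube $C_*\calE(U_\bullet)$ pairs with the total cofiber of the cube $F(U_\bullet)$.

By excision, $\int_{U_S}B$ is obtained from $(D_B^{\otimes_Br})_\natural$ by replacing the $p$-th factor with $BeB$ for $p\in S$. Hence the total cofiber of $F(U_\bullet)$ is $t^r(\nabla V)^{\otimes r}$, and the image of $\tr h$ in it is
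\begin{equation}\label{eq:top}
t^r\sum_{i_1,\dots,i_r}\nabla a_{i_1i_2}\otimes\nabla a_{i_2i_3}\otimes\dots\otimes\nabla a_{i_ri_1}.
\end{equation}
Modulo $t$ our algebras are free, and the factorization homology of a free algebra is given by labeled configurations \cite[Section~5]{AF}. Thus multiplication by $t^r$ gives maps
\[
C_*\Conf_r(U)\otimes_{\Sigma_r}V^{\otimes r}\to F(U),\qquad C_*\Conf_r(\R^3)\otimes_{\Sigma_r}V^{\otimes r}\to A .
\]
The first is an equivalence on total cofibers. On their sources, the pairing~\eqref{eq:pair} evaluates an embedding on a configuration. Up to a universal sign, $\nabla v$ in the $p$-th place corresponds to the fundamental class, relative to the boundary, of a slightly larger arc $I'_p\supset I_p$ labeled by $v$.

Next we lift $[K^\times]$ to the total fiber. Write the chords as $\{p_\nu,q_\nu\}$, $1\leq\nu\leq n$. Choose a family of framed immersions $f_\tau$, $\tau\in[-1,1]^n$, in which $\tau_\nu$ moves only the interior of $I_{p_\nu}$ and performs the $\nu$-th crossing change from negative to positive. Put
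\[
\Theta_\nu(S)=
\begin{cases}
\{\pm1\},&p_\nu,q_\nu\notin S;\\
[-1,1],&p_\nu\notin S,\ q_\nu\in S;\\
*,&p_\nu\in S.
\end{cases}
\]
Restricting $f_\tau$ gives a strict map of cubes $\prod_\nu\Theta_\nu(S)\to\calE(U_S)$. The total fiber of each square $C_*\Theta_\nu$ is $\Q$ in degree zero, with a generator lifting $[1]-[-1]$. The product of these generators is a lift of $[K^\times]$. So $J([K^\times])$ is the pairing of this lift with~\eqref{eq:top}.

Both the lift and the relative cycle $I'_1\times\dots\times I_r'$ are products over $\nu$, and the $\nu$-th factor is evaluated in a small ball around the $\nu$-th double point. There the pairing is the cycle
\[
\partial\bigl([-1,1]\times I'_{p_\nu}\times I'_{q_\nu}\bigr)\to\Conf_2(\R^3),\qquad(\tau_\nu,s,s')\mapsto(f_\tau(s),f_\tau(s')).
\]
The map $f_\tau(s)-f_\tau(s')$ has a single zero in the box. It is non-degenerate, and its sign is fixed by the convention on crossings. So we obtain the same generator of $H_2\Conf_2(\R^3)$ at every double point, and this generator is the bracket up to sign. The labeled arcs have degree zero, so grouping them in pairs produces no further signs. The result is $\pm t^rx_\Gamma$.
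\end{proof}

\begin{lemma}\label{l:weight}
There is a linear map $\widetilde\omega\colon H_0(A)\to\Q$ such that $\widetilde\omega(t^rx_\Gamma)=r!\,\omega(\Gamma)$ for all $\Gamma$.
\end{lemma}
\begin{proof}
As a graded commutative $\Lambda$-algebra, $A$ is free on $\bigoplus_{l\geq1}\mathfrak L_l$, where $\mathfrak L_l$ is spanned by iterated brackets of $l$ generators and has degree $l-2$. The elements $x_{ij,kl}=\{a_{ij},a_{kl}\}=x_{kl,ij}$ form a basis of $\mathfrak L_2$. Let $\pi\colon A\to\Lambda[\mathfrak L_2]$ be the algebra map that kills the other $\mathfrak L_l$.

Write $a^1,a^2,a^3$ for $a$ placed in the factors of a triple tensor product of matrix algebras, and $x^{12}=\{a^1,a^2\}$, and so on. The Leibniz rule gives $dx^{12}=-t[a^1+a^2,x^{12}]$, whence
\[
\pi\,d\{a^3,x^{12}\}=t\,[x^{13}+x^{23},x^{12}].
\]
The differential preserves the multiplicative ideal generated by $V$ and sends $\mathfrak L_2$ into it. A monomial of degree one with no factor from $V$ has one factor from $\mathfrak L_3$ and all the others from $\mathfrak L_2$. So $\pi$ takes the boundaries of degree zero into the ideal generated by the elements
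\begin{equation}\label{eq:4T}
\sum_g\bigl(x_{ig,kl}\,x_{gj,uv}-x_{ig,uv}\,x_{gj,kl}+x_{ij,kg}\,x_{gl,uv}-x_{kg,uv}\,x_{ij,gl}\bigr).
\end{equation}

A product of $n$ variables $x_{ij,kl}$ defines a directed graph on $\{1,\dots,r\}$ with a matching of its edges: each variable contributes the matched edges $i\to j$ and $k\to l$. If this graph is one directed cycle through all $r$ vertices, the matching is a chord diagram, and we send the monomial to the value of $\omega$ on it. We send all other monomials to zero.

Consider the product of~\eqref{eq:4T} with $n-2$ variables. For fixed $g$, the graphs of its four terms arise from one graph with $r-1$ edges by subdividing $i\to j$ or $k\to l$ at $g$. They contribute only if that graph is a directed cycle through all the vertices other than $g$. In this case they form a four-term relation. So our functional vanishes on the ideal. Applying it to the coefficient of $t^r$ in $\pi(-)$ defines $\widetilde\omega$. The terms of $x_\Gamma$ that contribute are the $r!$ terms with distinct indices, and each gives $\omega(\Gamma)$.
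\end{proof}

By~\eqref{eq:diff} and the two lemmas,
\begin{equation}\label{eq:Jdiff}
J(K')\neq J(K).
\end{equation}

\subsection{Isolating one class}
Put $m=r+1$. Let $C$ be the free associative $\Lambda$-algebra on the entries of two $m\times m$ matrices: $b$ of degree $-1$ and weight $1$, and $y$ of degree $0$ and weight $m$. Set
\[
db=-t\,b^2,\qquad dy=-t(by-yb).
\]
Define $D_C$ as before, and put $h_b=e\cdot\mathrm{Id}-t\nabla b$. Then $\tr(yh_b)$ is a cycle in $(D_C)_\natural$.

\begin{lemma}\label{l:one}
The weight $m$ part of $\HH_0(C)$ is one-dimensional over $\Q$ and is spanned by $\tr(yh_b)$. It lies in the image of the Hochschild homology of $C$ taken over $\Q$.
\end{lemma}
\begin{proof}
The complex $(D_C)_\natural$ splits according to the number of letters $y$. In weight $m$, the summand without $y$ lies in degrees $\leq1-m<0$. Two letters $y$ cannot occur, since $2m-r>m$.

The remaining summand is the cone of the map $\nabla v\cdot w\mapsto vw\mp wv$ on words with one letter $y$. Cyclic rotation acts freely on such words. So the cokernel of this map is the complex $Z$ of cyclic words, and $\nabla$ identifies the kernel with a shifted copy of $Z$. We get an exact sequence
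\[
H_{-1}(Z)\to\HH_0(C)^m\to H_0(Z).
\]
The complex $Z$ has the basis $t^sy_{i_0j_0}b_{i_1j_1}\cdots b_{i_sj_s}$ in degree $-s$, for $0\leq s\leq r$. It is the dual of the Hochschild chain complex of the algebra of $m\times m$ rational matrices, cut off after length $r$. As $r\geq2$, we have $H_{-1}(Z)=0$ and $H_0(Z)=\Q\cdot\tr y$. The class $\tr(yh_b)$ maps to $\tr y$, which proves the first claim.

For the second claim, consider the right dg $C$-module $M=(C^{m},d+tb)$, for which $y$ is a closed endomorphism. The module $M/t$ is free of finite rank over $C/t$. The $t$-adic filtration of $\Lambda$ therefore gives a finite filtration of the functor $\mathrm{Hom}_C(M,-)$ with quotients $(-\otimes_\Lambda\Q)^{m}$. This functor thus preserves sums, so $M$ is perfect. The trace of $y$ is then a class of weight $m$ in the Hochschild homology of $C$ over $\Q$. Its image in $\HH_0(C/t)$ is $\tr y\neq0$, so its image in $\HH_0(C)^m$ is non-zero.
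\end{proof}

Let $\lambda\in A$ be a cycle of degree and weight zero representing $J(K)$. Adjoin to $A$ a polynomial variable $\varepsilon$ of degree $0$ and weight $m$, with zero differential and zero brackets. The block matrices
\[
b\longmapsto\begin{pmatrix}a&0\\0&0\end{pmatrix},\qquad
y\longmapsto\varepsilon\begin{pmatrix}\mathrm{Id}_r&0\\0&-\lambda\end{pmatrix}
\]
define a weight-preserving map of dg algebras $C\to A[\varepsilon]$. We claim that for every framed knot $K''$,
\begin{equation}\label{eq:final}
W_{K''}\bigl(\tr(yh_b)\bigr)=\varepsilon\bigl(J(K'')-J(K)\bigr).
\end{equation}
The map takes the number of letters $y$ to the degree in $\varepsilon$. So the left side is linear in $\varepsilon$ and can be computed at $\varepsilon=1$. There the map factors through the free product of $B$ and $\Lambda[z]$, with $z\mapsto\lambda$, and $\tr(yh_b)$ goes to $\tr h-ze$. The class $ze$ is supported on an arc of $S^1$, so every knot sends it to $\lambda$. This proves~\eqref{eq:final}. By~\eqref{eq:Jdiff} and Lemma~\ref{l:one}, the map $W_K$ is zero on $\HH_0(C)^m$, while $W_{K'}$ is not.

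Finally, regrade by an even integer $\mu>m+r+1$. Both $C^{[\mu]}$ and $A[\varepsilon]^{[\mu]}$ are of finite type over $\Q$. Before regrading, the weight $w$ part of $(D_C)_\natural$ lies in degrees between $-w-r$ and $1$. So afterwards only $\HH_0(C)^m$ contributes to degree $i=\mu m$. Now forget the $\Lambda$-linear structure, and let
\[
\calA_0=\bigl(C^{[\mu]}\bigr)^{(1)}\longrightarrow\calA_1=\bigl(A[\varepsilon]^{[\mu]}\bigr)^{(3)}
\]
be the resulting map of disc algebras over $\Q$. On a framed knot it induces the map~\eqref{eq:wilson} over $\Q$. This map factors through Hochschild homology over $\Lambda$, and the first factor is surjective in degree $i$ by Lemma~\ref{l:one}. Hence it is zero on $H_i$ for $K$ and non-zero for $K'$. \qed

\begin{thebibliography}{99}

\bibitem{AF} D. Ayala, J. Francis.
Factorization homology of topological manifolds.
\emph{J. Topol.} 8 (2015), no.~4, 1045--1084.

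\bibitem{AFT0} D. Ayala, J. Francis, H. L. Tanaka.
Structured singular manifolds and factorization homology.
Preprint, 2012, arXiv:1206.5164.

\bibitem{AFT} D. Ayala, J. Francis, H. L. Tanaka.
Factorization homology of stratified spaces.
\emph{Selecta Math. (N.S.)} 23 (2017), no.~1, 293--362.

\bibitem{BN} D. Bar-Natan.
On the Vassiliev knot invariants.
\emph{Topology} 34 (1995), no.~2, 423--472.

\bibitem{BCT} C.-F. B\"odigheimer, F. Cohen, L. Taylor.
On the homology of configuration spaces.
\emph{Topology} 28 (1989), no.~1, 111--123.

\bibitem{CFG} K. Costello, J. Francis, O. Gwilliam.
Chern--Simons factorization algebras and knot polynomials.
Preprint, 2026, arXiv:2602.12412.

\bibitem{DZ} E. Dror, A. Zabrodsky.
Unipotency and nilpotency in homotopy equivalences.
\emph{Topology} 18 (1979), no.~3, 187--197.

\bibitem{FW} B. Fresse, T. Willwacher.
The intrinsic formality of $E_n$-operads.
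\emph{J. Eur. Math. Soc.} 22 (2020), no.~7, 2047--2133.

\bibitem{Gou} M. Goussarov.
On $n$-equivalence of knots and invariants of finite degree.
\emph{Topology of manifolds and varieties}, 173--192, Adv. Soviet Math. 18, Amer. Math. Soc., 1994.

\bibitem{HL} N. Habegger, X.-S. Lin.
On link concordance and Milnor's $\bar\mu$ invariants.
\emph{Bull. London Math. Soc.} 30 (1998), no.~4, 419--428.

\bibitem{Habiro} K. Habiro.
Claspers and finite type invariants of links.
\emph{Geom. Topol.} 4 (2000), 1--83.

\bibitem{LV} P. Lambrechts, I. Voli\'c.
Formality of the little $N$-disks operad.
\emph{Mem. Amer. Math. Soc.} 230 (2014), no.~1079.

\bibitem{HA} J. Lurie.
\emph{Higher Algebra}. 2017.

\bibitem{MC} H. R. Morton, P. R. Cromwell.
Distinguishing mutants by knot polynomials.
\emph{J. Knot Theory Ramifications} 5 (1996), no.~2, 225--238.

\bibitem{Stanford} T. Stanford.
Vassiliev invariants and knots modulo pure braid subgroups.
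Preprint, 1998, arXiv:math/9805092.

\bibitem{Volic} I. Voli\'c.
Finite type knot invariants and the calculus of functors.
\emph{Compos. Math.} 142 (2006), no.~1, 222--250.

\end{thebibliography}
\end{document}
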